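\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,hmargin={2.7cm,2.7cm},vmargin={3.3cm,3.3cm}]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hm}{\widehat{m}}
\newcommand{\hL}{\widehat{\Lambda}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
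\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Density decides for generic deformations of lattices]{Density decides sampling and interpolation for generic deformations of lattices in Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the density theorem of Enstad and Raum for connected Lie groups with a residually finite cocompact lattice, in particular for all linear semisimple groups. After a generic and arbitrarily small limit-periodic displacement of the lattice points, which does not change the covolume, the strict density conditions become sufficient for sampling and for interpolation. This holds simultaneously for any countable family of invariant spaces of analytic functions satisfying a mild regularity assumption. It follows that universal sets of sampling and interpolation in the sense of Olevskii and Ulanovskii exist on every Riemannian symmetric space of non-compact type, and that for every $\beta>-1$ the unit ball of $\C^n$ contains a set that is sampling for all Bergman spaces $A^2_\alpha$ with $\alpha<\beta$ and interpolating for all those with $\alpha>\beta$. The proof combines von Neumann dimension, interlacing polynomials on finite quotients, and property A.
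\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with sufficient density conditions for sampling and interpolation. Let $\Hi\subseteq L^2(G)$ be a reproducing kernel Hilbert space on a locally compact group $G$ that is invariant under left translations, and let $k_e$ be its kernel at the identity. A set $\Sigma\subseteq G$ is \emph{sampling} for $\Hi$ if $\sum_{x\in\Sigma}|f(x)|^2$ is comparable to $\|f\|^2$ on $\Hi$, and \emph{interpolating} if every element of $\ell^2(\Sigma)$ is the restriction of a function in $\Hi$.

Enstad and Raum \cite{ER} extended Landau's necessary conditions \cite{La} to all unimodular groups. From the invariant measures on the hull of $\Sigma$ they defined a lower and an upper covolume, and for localized $\Hi$ they proved that
\begin{equation}\label{eq:ER}
\begin{aligned}
\text{$\Sigma$ is sampling} &\implies \|k_e\|^2\covol_+(\Sigma)\le 1,\\
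\text{$\Sigma$ is interpolating} &\implies \|k_e\|^2\covol_-(\Sigma)\ge 1 .
\end{aligned}
\end{equation}

One would like to know to what extent these implications can be reversed. In one complex variable, strict density conditions are sufficient. This is Beurling's theorem for functions band-limited to an interval, and Seip's theorem \cite{Se1} for Bergman spaces on the disc. For disconnected spectra or in several variables no density condition can be sufficient for all point sets. However, Olevskii and Ulanovskii \cite{OU} discovered that suitable small perturbations of a Euclidean lattice are \emph{universal}: whether they are sampling or interpolating for a Paley--Wiener space depends only on the measure of the spectrum. Their argument rests on Fourier analysis along the lattice, which is not available in a non-commutative group.

Our aim is to show that the same phenomenon occurs in non-amenable groups such as $SO(n,1)$, $SU(n,1)$ and $SL(n,\R)$, and that it is typical. From now on $G$ is a connected non-compact Lie group with a residually finite cocompact lattice $\Gamma$. Every connected non-compact linear semisimple group has such a lattice, by \cite{Bor} and Malcev's theorem. We realize $C_r^*(G)$ as the norm closure of the right convolution operators by $C_c(G)$ on $L^2(G)$, and we write $\tau$ for the Plancherel trace.

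\begin{definition}\label{def:regular}
A non-zero left-invariant reproducing kernel Hilbert space $\Hi\subseteq L^2(G)$ with orthogonal projection $P$ is \emph{regular} if for every $\epsilon>0$ there are $a,b\in C_r^*(G)$ such that
\begin{enumerate}[label=(\alph*)]
\item $0\le a\le P\le b\le 1$ and $\tau(b-a)<\epsilon$;
\item the range of $b$ consists of analytic vectors for the right regular representation.
\end{enumerate}
\end{definition}

For Paley--Wiener spaces, these conditions hold when the spectrum is bounded and Jordan measurable. They also hold for the spaces of matrix coefficients of discrete series representations of semisimple groups with an analytic window, see Section~\ref{sec:examples}.

We call $\Lambda\subseteq G$ \emph{periodic} if it is a finite union of cosets $\Gamma'x$ of a finite-index subgroup $\Gamma'\le\Gamma$. Such a set has a profinite completion $\hL$, which carries a natural measure $\hm$ whose total mass is the density of $\Lambda$ (Section~\ref{subsec:periodic}). A \emph{window} is a Borel set $W\subseteq\hL$ with $\hm(W)>0$ and $\hm(\partial W)=0$. Let $U$ be an open ball around $e$ for a left-invariant metric, of any radius not exceeding a third of the minimal distance in $\Lambda$. For a window $W$ and a continuous map $\vartheta\colon\hL\to U$ we put
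\[ \Lambda(W,\vartheta)=\{\lambda\vartheta(\lambda):\lambda\in\Lambda\cap W\}. \]
When $\Lambda=\Gamma$, this is a model set with profinite internal group, deformed in the sense of \cite{BaLe}. When moreover $W=\hL$, it is just the lattice with every point moved slightly. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Lambda\subseteq G$ be non-empty and periodic, and let $\mathcal F$ be a countable family of regular spaces on $G$. For all $\vartheta$ in a dense $G_\delta$ subset of $C(\hL,U)$ and all windows $W$, the set $\Sigma=\Lambda(W,\vartheta)$ is a Delone set with
\[ \covol_-(\Sigma)=\covol_+(\Sigma)=\frac{1}{\hm(W)}, \]
and the following hold for every $\Hi\in\mathcal F$ with $\|k_e\|^2\ne\hm(W)$:
\begin{enumerate}
\item $\Sigma$ is sampling for $\Hi$ if and only if $\|k_e\|^2\covol_+(\Sigma)<1$.
\item $\Sigma$ is interpolating for $\Hi$ if and only if $\|k_e\|^2\covol_-(\Sigma)>1$.
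\end{enumerate}
\end{theorem}

The substance of the theorem is a statement about periodic sets. We call a map on a periodic set \emph{periodic} if it is constant on the orbits of some finite-index subgroup of $\Gamma$.

\begin{theorem}\label{thm:periodic}
Let $\Hi$ be regular, let $\Lambda$ be periodic, and let $V$ be a neighborhood of $e$. If $\dens\Lambda>\|k_e\|^2$ (resp.\ $\dens\Lambda<\|k_e\|^2$), then there is a periodic map $u\colon\Lambda\to V$ such that $\{\lambda u(\lambda):\lambda\in\Lambda\}$ is sampling (resp.\ interpolating) for $\Hi$.
\end{theorem}

\subsection{Symmetric spaces and Bergman spaces}

Let $X$ be a Riemannian symmetric space of non-compact type, of any rank. For a bounded Borel subset $S$ of the closed positive Weyl chamber, let $PW_S(X)$ be the space of functions in $L^2(X)$ whose Helgason--Fourier transform is carried by $S$. Let $\sigma(S)$ be the Plancherel measure of $S$.

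\begin{theorem}\label{thm:symmetric}
For every $D>0$ there is a Delone set $Z\subseteq X$ with the following properties:
\begin{enumerate}
\item If $S$ is compact and $\sigma(S)\neq D$, then $Z$ is sampling for $PW_S(X)$ if and only if $\sigma(S)<D$.
\item If $S$ is bounded and open and $\sigma(S)\neq D$, then $Z$ is interpolating for $PW_S(X)$ if and only if $\sigma(S)>D$.
\end{enumerate}
If $D=1/\vol(\Gamma\backslash X)$ for a torsion-free cocompact lattice $\Gamma$ in the connected isometry group, then $Z$ can be obtained from any orbit of $\Gamma$ by an arbitrarily small displacement.
\end{theorem}

For the second application, let $A^2_\alpha$, $\alpha>-1$, be the space of holomorphic functions on the unit ball $\B^n\subseteq\C^n$ that are square-integrable against $(1-|z|^2)^\alpha$. Here sampling and interpolation refer, as usual, to the normalized values $(1-|z|^2)^{(n+1+\alpha)/2}f(z)$. For $n=1$, Seip \cite{Se2} found sets that switch from sampling to interpolating at a single value of $\alpha$. Such sets exist in every dimension.

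\begin{theorem}\label{thm:ball}
For every $n\ge1$ and $\beta>-1$ there is a hyperbolically separated set $Z\subseteq\B^n$ that is sampling for $A^2_\alpha$ whenever $-1<\alpha<\beta$, and interpolating for $A^2_\alpha$ whenever $\alpha>\beta$.
\end{theorem}

\subsection{Relation to earlier work}

After \cite{OU}, Matei and Meyer \cite{MM} showed that simple quasicrystals are universal, and this was extended to a class of locally compact abelian groups in \cite{AACM}. For one space at a time, sets of sampling and of interpolation with nearly critical density have been constructed in weighted Fock spaces \cite{GHOR}, in Bergman spaces with exponential weights \cite{HWZ}, and, by Bownik and van Velthoven \cite{BV1,BV2}, in general reproducing kernel Hilbert spaces over metric measure spaces. The results of \cite{BV1,BV2} assume doubling at large scales and weak annular decay, so they do not apply to non-amenable groups.

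For lattices in general unimodular groups there is a converse of a different kind, in which the analyzing vector, and hence the space $\Hi$, is chosen to fit the lattice \cite{Bek,RV}. For a prescribed space on a semisimple group, the results known to us outside one complex variable leave a gap between necessary and sufficient conditions. We refer to \cite{Pe} for sampling on symmetric spaces, to \cite{JMT} for interpolation in the ball, and to \cite{CV} for necessary conditions on lattice orbits in bounded symmetric domains.

\subsection{Proof techniques and technical comments}

To prove the interpolation part of Theorem~\ref{thm:periodic}, we split $\Lambda$ into periodic classes of small density and place one class at a time, working in the orthogonal complement of the kernels that have already been placed. Each point of the current class is first replaced by a finite cluster of nearby candidates. By analyticity, the clusters along a single orbit can be chosen to detect all of $\Hi$. This allows us to weight the clusters so that they share the available von Neumann dimension equally, by a scaling in the spirit of Barthe \cite{Ba} and Forster \cite{Fo}. We then select one candidate from each cluster. The selection requires a large ratio between the available dimension and the density of the class, but the dimension it uses up is exactly that density. This is why the critical value is reached. For sampling, a nearly critical interpolating subset leaves a null space of small dimension, and the remaining points take care of it.

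The selection relies on the work of Marcus, Spielman and Srivastava \cite{MSS}, which entered sampling theory through \cite{NOU} and was put in selector form in \cite{BL,Bow}. The difficulty is that the selector has to be periodic, since otherwise there is no dimension to work with in the next step. This is a real constraint in non-amenable groups, where small displacements can change densities. For instance, moving all points of a cocompact Fuchsian orbit a distance $\delta$ away from the origin multiplies the number of points in a large disc by about $e^{-\delta}$. We therefore select on a finite quotient and lift the resulting operator inequality by means of property A, as in operator norm localization \cite{CTWY}.

Our results are qualitative, and they say nothing about the critical density itself. They also leave open the case of model sets with connected internal group, and that of projective representations which do not lift to a group with a residually finite cocompact lattice.

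\subsection{Structure of the paper}

Section~\ref{sec:covolume} computes the covolume of $\Lambda(W,\vartheta)$, and Section~\ref{sec:selectors} constructs periodic selectors. Theorems~\ref{thm:periodic} and~\ref{thm:main} are proved in Section~\ref{sec:sampling}. Section~\ref{sec:examples} treats coherent systems and contains the proofs of Theorems~\ref{thm:symmetric} and~\ref{thm:ball}.

\subsection{Notation}

We fix a Haar measure $m$ and a left-invariant Riemannian distance $\dist$ on $G$. Since $G$ has a lattice, it is unimodular. A set is \emph{separated} if the distances between its points are bounded away from zero, and \emph{Delone} if in addition it meets every ball of some fixed radius. The right regular representation is denoted by $\rho$, and $\one_E$ denotes multiplication by the indicator function of $E$.

\section{Covolumes of limit-periodic point sets}\label{sec:covolume}

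In this section we describe the point sets in Theorem~\ref{thm:main} and show that the deformation does not affect their covolume.

\subsection{Periodic sets and their completions}\label{subsec:periodic}

The group $\Gamma$ is infinite and finitely generated. Let $\Gamma_n$ be the intersection of its subgroups of index at most $n$. The groups $\Gamma_n$ are normal and of finite index, they decrease to $\{e\}$, and every finite-index subgroup contains one of them. In particular $\covol(\Gamma_n)\to\infty$. Moreover,
\begin{equation}\label{eq:injectivity}
\inf\{\dist(x,\gamma x):x\in G,\ \gamma\in\Gamma_n\setminus\{e\}\}\longrightarrow\infty .
\end{equation}
Indeed, by normality and cocompactness $x$ may be restricted to a compact set, and only finitely many elements of $\Gamma$ move a point of that set by less than a given distance.

A periodic set $\Lambda$ is separated, and it is $\Gamma_n$-invariant for all large $n$. For such $n$ we put
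\[ \dens\Lambda=\frac{|\Gamma_n\backslash\Lambda|}{\covol(\Gamma_n)},\qquad \hL=\varprojlim_n\,\Gamma_n\backslash\Lambda . \]
The compact space $\hL$ contains $\Lambda$ as a dense subset. The closures of the $\Gamma_n$-orbits are called \emph{cylinders} of level $n$, and $\hm$ is the measure giving each of them mass $1/\covol(\Gamma_n)$. There are countably many clopen sets $W\subseteq\hL$. They correspond to the periodic subsets of $\Lambda$, and $\hm(W)=\dens(\Lambda\cap W)$. Locally constant maps on $\hL$ correspond to periodic maps on $\Lambda$, and they are dense in $C(\hL,U)$.

For a window $W$, let $W_n^-$ be the union of the cylinders of level $n$ contained in $W$, and let $W_n^+$ be the union of those that meet $W$. Then
\begin{equation}\label{eq:clopen}
W_n^-\subseteq W\subseteq W_n^+,\qquad \hm(W_n^+\setminus W_n^-)\to0 .
\end{equation}
Every number in $(0,\dens\Lambda]$ is the measure of a window: order the cylinders lexicographically and take an initial segment of $\hL$.

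\subsection{The covolume}

We recall the definitions of \cite{ER} for a Delone set $\Sigma$. Its \emph{hull} $\Omega(\Sigma)$ is the closure of $\{x\Sigma:x\in G\}$ in the compact space of closed subsets of $G$ with the Chabauty--Fell topology. An invariant probability measure $\mu$ on the hull determines a number $\covol_\mu(\Sigma)$ through
\begin{equation}\label{eq:weil}
\int_{\Omega(\Sigma)}\sum_{y\in\Xi}\varphi(y)\,d\mu(\Xi)=\frac1{\covol_\mu(\Sigma)}\int_G\varphi\,dm,\qquad\varphi\in C_c(G).
\end{equation}
The infimum and the supremum of these numbers are $\covol_-(\Sigma)$ and $\covol_+(\Sigma)$.

\begin{proposition}\label{prop:covolume}
Let $W$ be a window and $\vartheta\in C(\hL,U)$. Then $\Sigma=\Lambda(W,\vartheta)$ is a Delone set, its hull carries an invariant probability measure, and $\covol_\pm(\Sigma)=1/\hm(W)$.
\end{proposition}

\begin{proof}
The set $\Sigma$ is separated by the choice of $U$, and it is relatively dense because $W_n^-\ne\emptyset$ for large $n$. Choose $\vartheta_n\in C(\hL,U)$, constant on cylinders of level $n$, with $\vartheta_n\to\vartheta$ uniformly. The sets $\Sigma_n^\pm=\Lambda(W_n^\pm,\vartheta_n)$ are $\Gamma_n$-invariant.

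Let $x_n$ be uniformly distributed in a fundamental domain for $G/\Gamma_n$. The law of $x_n\Sigma_n^-$ is $G$-invariant. The probability that $x_n(\Sigma_n^+\setminus\Sigma_n^-)$ meets a compact set $B$ is at most $m(B)\,\hm(W_n^+\setminus W_n^-)$, which tends to zero. Since also $\vartheta_n\to\vartheta$, the laws of $x_n\Sigma$ and of $x_n\Sigma_n^-$ have the same weak* limit points. Any of these is an invariant probability measure on $\Omega(\Sigma)$.

Next, fix $\epsilon>0$ and a non-negative $\varphi\in C_c(G)$ of integral one. There are $\delta>0$ and non-negative $\varphi^\pm\in C_c(G)$, with integrals as close to one as we like, such that $\varphi^-(y)\le\varphi(y')\le\varphi^+(y)$ whenever $\dist(y,y')<\delta$. For large $n$, the function $h(x)=\sum_{y\in x\Sigma}\varphi(y)$ then lies between the functions
\[ h^\pm(x)=\sum_{y\in x\Sigma_n^\pm}\varphi^\pm(y). \]
These are continuous functions on $G/\Gamma_n$. Their means are $\hm(W_n^\pm)\int\varphi^\pm\,dm$, which we may assume to be within $\epsilon$ of $\hm(W)$.

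Let $\nu_0$ be the normalized Haar measure on a compact set $B\subseteq G$ so large that $Bx\Gamma_n=G$ for all $x\in G$. If $g$ has law $\nu_0$, then the law of $gx\Gamma_n$ dominates a positive multiple, independent of $x$, of the invariant measure on $G/\Gamma_n$. Hence averaging over $\nu_0$ preserves the mean of a function and contracts its oscillation by a fixed factor. So there is a convolution power $\nu$ of $\nu_0$ such that
\[ \Big|\int h(gx)\,d\nu(g)-\hm(W)\Big|\le2\epsilon,\qquad x\in G. \]
The function $\varphi'(y)=\int\varphi(gy)\,d\nu(g)$ lies in $C_c(G)$ and has integral one. We have shown that $|\sum_{y\in\Xi}\varphi'(y)-\hm(W)|\le2\epsilon$ for all translates $\Xi$ of $\Sigma$. Since $\Sigma$ is separated, this sum is continuous on the hull, and the estimate holds for all $\Xi\in\Omega(\Sigma)$. By \eqref{eq:weil}, $|\covol_\mu(\Sigma)^{-1}-\hm(W)|\le2\epsilon$ for every invariant probability measure $\mu$.
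\end{proof}

\section{Periodic selectors}\label{sec:selectors}

The goal of this section is Proposition~\ref{prop:selector}, which selects one point from each cluster of a periodic family in a periodic way.

\subsection{Equivariant and local operators}

Let each of $Y,Y'$ be either $G$ with Haar measure or a periodic set with counting measure. For a bounded operator $T\colon L^2(Y)\to L^2(Y')$ commuting with left translations by $\Gamma_n$, put
\[ \tau(T^*T)=\frac{\|T\one_{E}\|_{\mathrm{HS}}^2}{\covol(\Gamma_n)}, \]
where $E$ is a fundamental domain for $\Gamma_n$ in $Y$. This is the usual faithful normal $\Gamma_n$-trace \cite{At}, normalized so as not to depend on $n$. It satisfies $\tau(T^*T)=\tau(TT^*)$, and on $G$-equivariant operators it is the Plancherel trace. We write $\rk T$ for the trace of the projection onto $(\ker T)^\perp$, so that $\rk T=\rk T^*$. The identity on $\ell^2(\Lambda)$ has trace $\dens\Lambda$, and the projection onto an invariant reproducing kernel Hilbert space has trace $\|k_e\|^2$.

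The operator $T$ has \emph{propagation} at most $r$ if $\one_{E'}T\one_E=0$ whenever $\dist(E,E')>r$. We call $T$ \emph{local} if, for some $n$, it is a norm limit of bounded $\Gamma_n$-equivariant operators of finite propagation. Sums, products and adjoints of local operators are local, and so are continuous functions of self-adjoint local operators. Every element of $C_r^*(G)$ is local.

\subsection{Selectors in finite dimensions}

We use \cite[Theorem 1.4]{MSS} in the following form, which follows from the original by rescaling and adding short deterministic vectors. If $v_i$ are finitely many independent, finitely supported random vectors in $\C^d$ with $\sum_i\E v_iv_i^*\le s$ and $\E\|v_i\|^2\le s'$, then some outcome satisfies
\begin{equation}\label{eq:MSS}
\Big\|\sum_iv_iv_i^*\Big\|\le(\sqrt s+\sqrt{s'})^2 .
\end{equation}
Part (i) of the next lemma is a variant of the selector theorem of Bownik and Londner \cite{BL}. Part (ii) applies the barrier argument of \cite{MSS} to the smallest root.

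\begin{lemma}\label{lem:finite}
Let $u_{ij}\in\C^d$, where $1\le i\le N$ and $1\le j\le q$. Suppose that $S=\sum_{i,j}u_{ij}u_{ij}^*\le1$, and put $t_i=\sum_j\|u_{ij}\|^2$.
\begin{enumerate}
\item If all $t_i\ge5001$, there are indices $j(i)$ such that the Gram matrix of $(u_{i,j(i)})_i$ is at least $1/(8q)$.
\item If all $t_i\le1/8$, there are indices $j(i)$ such that $q\sum_iu_{i,j(i)}u_{i,j(i)}^*+1-S\ge1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Discard the vectors with $\|u_{ij}\|^2<1/q$. This leaves $t_i\ge5000$. For each $i$, draw two independent random unit vectors, each equal to $u_{ij}/\|u_{ij}\|$ with probability $\|u_{ij}\|^2/t_i$. By \eqref{eq:MSS} with $s=1/2500$ and $s'=1$, there is an outcome for which the Gram matrix $M$ of these $2N$ unit vectors satisfies $M\le21/20$.

The matrix $M'=21/20-M$ is positive, has norm at most $21/20$, and has diagonal entries $1/20$. Write it as the Gram matrix of $N$ pairs of vectors, and choose one vector from each pair uniformly at random. By \eqref{eq:MSS}, for some choice the corresponding principal submatrix of $M'$ has norm at most $(\sqrt{21/40}+\sqrt{1/20})^2<9/10$. The same submatrix of $M$ is then at least $3/20>1/8$. Undoing the normalization costs a factor of at most $q$.

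(ii) Let $v_i$ be independent and uniformly distributed on $\sqrt q\,u_{i1},\dots,\sqrt q\,u_{iq}$, and put $A_i=\E v_iv_i^*$. Thus $\sum_iA_i=S$ and $\tr A_i=t_i$. We regard $1-S$ as a sum of deterministic positive rank-one matrices. By \cite[Theorem 4.5]{MSS}, the characteristic polynomials of $1-S+\sum_iv_iv_i^*$, weighted by their probabilities, form an interlacing family. Common interlacings are preserved by the reflection $x\mapsto-x$. So by \cite[Theorem 3.4]{MSS}, for some outcome the smallest eigenvalue is at least the smallest root of the expected polynomial. By repeated use of \cite[Lemma 4.2]{MSS},
\[ \E\det\Big(1-S+\sum_iv_iv_i^*-x\Big)=\prod_i(1+\partial_i)\,p_x(z)\Big|_{z=0},\qquad p_x(z)=\det\Big(1-S-x+\sum_iz_iA_i\Big). \]
It suffices to show that this is positive for every $x\le1/4$.

A point $z\in\R^N$ is \emph{above the roots} of a real stable polynomial $p$ if $p>0$ on $z+[0,\infty)^N$. Above the roots, the functions $\Phi_p^i=\partial_ip/p$ are non-negative, and they are non-increasing and convex in each variable \cite[Lemma 5.7]{MSS}. We claim that if $z$ is above the roots of $p$ and $\Phi_p^j(z)\le1/2$, then $z'=z-\frac12e_j$ is above the roots of $p'=(1+\partial_j)p$, and
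\begin{equation}\label{eq:barrier}
\Phi^i_{p'}(z')\le\Phi_p^i(z)\qquad\text{for all } i.
\end{equation}
Indeed, for $y\ge z$ the polynomial $s\mapsto p(y+se_j)$ has only negative roots $-r_k$, and $\sum_k1/r_k=\Phi_p^j(y)\le1/2$. Hence all $r_k\ge2$, so $z'$ is above the roots of $p$, and therefore of $p'=p\,(1+\Phi_p^j)$. Taking $y=z$ gives $\Phi_p^j(z')=\sum_k(r_k-\frac12)^{-1}\le2/3$. Since $\partial_i\Phi_p^j=\partial_j\Phi_p^i\le0$, convexity yields
\[ \Phi_{p'}^i(z')=\Phi_p^i(z')+\frac{\partial_j\Phi_p^i(z')}{1+\Phi_p^j(z')}\le\Phi_p^i(z')+\tfrac12\partial_j\Phi_p^i(z')\le\Phi_p^i(z). \]

Now let $x\le1/4$. At $z=(\frac12,\dots,\frac12)$, the matrix defining $p_x$ is $1-S/2-x\ge1/4$. So this point is above the roots of $p_x$, and $\Phi^i_{p_x}(z)\le4t_i\le1/2$ for all $i$. The polynomial $p_x$ is real stable, and $1+\partial_j$ preserves real stability; see \cite[Section 3.2]{MSS}, applied after the substitution $z\mapsto-z$ for the second assertion. Using \eqref{eq:barrier} for $j=1,\dots,N$ in turn, we find that $0$ is above the roots of $\prod_i(1+\partial_i)p_x$.
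\end{proof}

\subsection{Lifting from finite quotients}

Let $I$ be a non-empty periodic set, and let $B$ be a $\Gamma_n$-equivariant matrix on $I$ of finite propagation. It induces a matrix $B^{(n)}$ on the finite set $\Gamma_n\backslash I$, given by
\[ B^{(n)}_{\bar x\bar y}=\sum_{\gamma\in\Gamma_n}B_{x,\gamma y}. \]
The map $B\mapsto B^{(n)}$ is a unital $*$-homomorphism. When $\Gamma$ is not amenable, it need not be contractive. In the opposite direction we have the following.

\begin{lemma}\label{lem:lift}
Let $r,M,\epsilon>0$. If $n$ is sufficiently large, then every self-adjoint $\Gamma_n$-equivariant matrix $B$ on $I$ with propagation at most $r$, entries bounded by $M$, and $B^{(n)}\ge0$ satisfies $B\ge-\epsilon$.
\end{lemma}

\begin{proof}
Discrete subgroups of connected Lie groups are exact \cite{KW}, so $\Gamma$ has property A \cite{Oz}. The metric space $I$ has bounded geometry and is coarsely equivalent to $\Gamma$, so it has property A as well. This means (see \cite[Chapter 4]{NY}) that for every $\delta>0$ there are $R>0$ and non-negative unit vectors $\xi_x\in\ell^2(I)$, supported within distance $R$ of $x$, such that $\langle\xi_x,\xi_y\rangle\ge1-\delta$ whenever $\dist(x,y)\le r$.

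Put $B'_{xy}=\langle\xi_x,\xi_y\rangle B_{xy}$. By the Schur test, $\|B-B'\|\le\epsilon$ if $\delta$ is small in terms of $I,r,M$ and $\epsilon$. For finitely supported $f$ we have
\[ \langle B'f,f\rangle=\sum_{z\in I}\langle Bf_z,f_z\rangle,\qquad f_z(x)=\xi_x(z)f(x), \]
and each $f_z$ is supported in a ball of radius $R$. Take $n$ so large that the infimum in \eqref{eq:injectivity} exceeds $2R+r$. Then such a ball injects into $\Gamma_n\backslash I$, and $B_{xy}=B^{(n)}_{\bar x\bar y}$ for all $x,y$ in it. Hence every term of the sum is non-negative, and $B'\ge0$.
\end{proof}

Let $J$ be a non-empty periodic set, and let $F\subseteq G$ be a set of $q$ elements such that the \emph{clusters} $\lambda F$, $\lambda\in J$, are pairwise disjoint. A \emph{selector} is a subset of $JF$ that contains exactly one point of each cluster. A periodic selector has the form $\{\lambda u(\lambda):\lambda\in J\}$ for a periodic map $u\colon J\to F$.

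\begin{proposition}\label{prop:selector}
Let $K$ be a local operator on $\ell^2(JF)$ with $0\le K\le1$, and put $t_\lambda=\sum_{x\in\lambda F}K_{xx}$.
\begin{enumerate}
\item If all $t_\lambda\ge10^4$, there is a periodic selector $T$ with $\one_TK\one_T\ge\frac1{16q}\one_T$.
\item If all $t_\lambda\le1/10$, there is a periodic selector $T$ with $qK^{1/2}\one_TK^{1/2}+1-K\ge1/8$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small in terms of $q$. Choose a self-adjoint matrix $Y_0$ of finite propagation, equivariant under some $\Gamma_{n_0}$, with $\|Y_0-K^{1/2}\|<\delta/3$. Let $M=\sup_x\sum_y|(Y_0)_{xy}|$. Then $Y_0$ and all $Y_0^{(n)}$, $n\geq n_0$, have norm at most $M$. The spectrum of $Y_0$ lies in $[-\delta/3,1+\delta/3]$. So there is a real polynomial $g$ with $|g|\le1$ on $[-M,M]$ and $|g(s)-s|<2\delta/3$ on the spectrum of $Y_0$. The matrix $Y=g(Y_0)$ has finite propagation, and
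\[ \|Y-K^{1/2}\|<\delta,\qquad\|Y\|\le1,\qquad\|Y^{(n)}\|=\|g(Y_0^{(n)})\|\le1\quad(n\ge n_0). \]

We apply Lemma~\ref{lem:finite} to the columns of $Y^{(n)}$, grouped according to the clusters. For large $n$, the column indexed by $\bar x$ has squared norm $(Y^2)_{xx}$ by \eqref{eq:injectivity}, and this is within $2\delta$ of $K_{xx}$. So the hypothesis of the relevant part of the lemma holds. Let $T\subseteq JF$ be the preimage of the selector that it provides. In the two cases, respectively, put
\[ B=\one_TY^2\one_T-\tfrac1{8q}\one_T,\qquad B=qY\one_TY+1-Y^2-\tfrac14 . \]
Then $B^{(n)}\ge0$. The propagation and the entries of $B$ are bounded independently of $n$ and $T$, so Lemma~\ref{lem:lift} gives $B\ge-\delta$ once $n$ is large. In the first case we compress this inequality by $\one_T$. Replacing $Y$ by $K^{1/2}$ changes $B$ by at most $2(q+1)\delta$ in norm, and both assertions follow.
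\end{proof}

\subsection{Balancing the clusters}

To apply Proposition~\ref{prop:selector} we need control of every $t_\lambda$, whereas a dimension count controls only their average. We achieve this by a change of weights.

Let $J$ be $\Gamma_n$-invariant with orbits $J_1,\dots,J_N$, let $A\colon L^2(G)\to\ell^2(JF)$ be local and $\Gamma_n$-equivariant, and put $A_i=\one_{J_iF}A$. We identify $w\in(0,\infty)^N$ with the operator $\sum_iw_i\one_{J_iF}$, and we define
\[ S_w=A^*wA=\sum_iw_iA_i^*A_i,\qquad K_w=w^{1/2}A(1+S_w)^{-1}A^*w^{1/2}. \]
The operator $K_w$ is local and $0\le K_w\le1$. For $\lambda\in J_i$, the sum of its diagonal entries over $\lambda F$ equals
\[ t_i(w)=\covol(\Gamma_n)\,\tau\big(w_iA_i(1+S_w)^{-1}A_i^*\big). \]
Summing over $i$ gives
\begin{equation}\label{eq:average}
\frac1N\sum_{i=1}^Nt_i(w)=\frac{\tau\big(S_w(1+S_w)^{-1}\big)}{\dens J}.
\end{equation}

\begin{lemma}\label{lem:balance}
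For all $\theta,L>0$ there is $w\in(0,L]^N$ such that $t_i(w)\le\theta$ for every $i$, with equality whenever $w_i<L$.
\end{lemma}

\begin{proof}
All the operators $A_i^*A_i$ are supported on $(\ker A)^\perp$, and $\rk A\le\dens(JF)<\infty$. So we are working in a von Neumann algebra with a finite trace. The function
\[ \Psi(w)=\covol(\Gamma_n)\,\tau\big(\log(1+S_w)\big)-\theta\sum_i\log w_i \]
is smooth, and $w_i\partial_i\Psi(w)=t_i(w)-\theta$. Its first term is non-negative, so on $(0,L]^N$ it tends to infinity as $\min_iw_i\to0$. It therefore has a minimum in $(0,L]^N$. At the minimum $\partial_i\Psi\le0$, with equality if $w_i<L$.
\end{proof}

\section{Sampling and interpolation in regular spaces}\label{sec:sampling}

In this section we prove Theorem~\ref{thm:periodic}, first for interpolation and then for sampling, and we deduce Theorem~\ref{thm:main}. Throughout, $\Hi$ is a regular space with projection $P$, and $\kappa=\|k_e\|^2=\tau(P)$.

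\subsection{Restriction operators}

Call $c\in C_r^*(G)$ \emph{analytic} if its range consists of analytic vectors for $\rho$. If $a$ and $b$ are as in Definition~\ref{def:regular}, then $a=Pa$ and $bP=P$, so both are analytic. For an analytic $c$ and a separated set $\Sigma$, put
\[ R_\Sigma^cf=(cf)|_\Sigma,\qquad f\in L^2(G). \]

\begin{lemma}\label{lem:restriction}
Let $c$ be analytic and let $\Sigma$ be separated.
\begin{enumerate}
\item The operators $C(x)f=((cf)(\lambda x))_{\lambda\in\Sigma}$ are bounded from $L^2(G)$ to $\ell^2(\Sigma)$, and $x\mapsto C(x)$ is real-analytic in the operator norm.
\item If $\Sigma$ is periodic, then $R^c_\Sigma$ is local.
\item If $\Sigma$ is sampling (resp.\ interpolating) for $\Hi$, then so is $\{\lambda u(\lambda):\lambda\in\Sigma\}$ whenever $\sup_\lambda\dist(e,u(\lambda))$ is sufficiently small.
\item The space $\Hi$ satisfies the hypotheses of \cite[Theorem 1.1]{ER}, so that \eqref{eq:ER} holds.
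\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k>1+\frac12\dim G$. Let $H^k$ be the Sobolev space of functions whose left-invariant derivatives of order at most $k$ lie in $L^2(G)$. For every closed ball $B\subseteq G$, the local Sobolev inequality and left invariance give a constant $M$ with
\begin{equation}\label{eq:sobolev}
\sum_{\lambda\in\Sigma}\|f(\lambda\,\cdot)\|^2_{C^1(B)}+\int_G\sup_{y\in xB}|f(y)|^2\,dm(x)\le M\|f\|_{H^k}^2 .
\end{equation}
By the closed graph theorem, $c\colon L^2(G)\to H^k$ and the inclusion $\Hi\to H^k$ are bounded. The second term in \eqref{eq:sobolev} gives the localization hypothesis of \cite{ER}, which proves (iv). By the first term, a displacement of size $\delta\le1$ changes the restriction operator $\Hi\to\ell^2(\Sigma)$ by $O(\delta)$ in norm. Being bounded below and being surjective are open conditions, so (iii) follows.

It also follows that $C(x)$ is bounded. For fixed $f$, the map $x\mapsto\rho(x)cf$ is analytic with values in $L^2(G)$. So are its derivatives along right-invariant differential operators, which means that it is analytic with values in $H^k$. Hence $x\mapsto C(x)f$ is analytic. To pass to the operator norm, work in a chart around $x_0$. The operators $\partial^\alpha C(x_0)$ are bounded by the Banach--Steinhaus theorem. The closed, convex, symmetric sets
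\[ \{f:\|\partial^\alpha C(x_0)f\|\le l^{|\alpha|+1}\alpha!\ \text{ for all }\alpha\},\qquad l=1,2,\dots, \]
cover $L^2(G)$, so one of them contains a ball around $0$. The Taylor series of $C$ therefore converges in norm near $x_0$, and its sum is $C(x)$ by the identity theorem. This proves (i).

By (i), $R_\Sigma^c=C(e)$ is a norm limit of operators $\int\varphi(x)C(x)\,dm(x)$ with $\varphi\in C_c(G)$. Each of these is the product of $c$ and the equivariant finite-propagation operator $f\mapsto(\int\varphi(x)f(\lambda x)\,dm(x))_{\lambda\in\Sigma}$. This proves (ii).
\end{proof}

The next lemma is where analyticity and the connectedness of $G$ matter. Note that the orbit in it may be arbitrarily sparse.

\begin{lemma}\label{lem:cluster}
Let $\Sigma=\Gamma_ng$ be a single orbit, and let $V$ be an open neighborhood of $e$. There are a finite set $F\subseteq V$ and $\alpha>0$ such that
\[ \sum_{\lambda\in\Sigma}\sum_{u\in F}|f(\lambda u)|^2\ge\alpha\|f\|^2,\qquad f\in\Hi . \]
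\end{lemma}

\begin{proof}
Define $C(x)$ as in Lemma~\ref{lem:restriction}, with $c=b$ as in Definition~\ref{def:regular}. If a continuous linear functional vanishes on $C(u)$ for all $u\in V$, then by analyticity it vanishes on $C(x)$ for all $x\in G$. By the Hahn--Banach theorem, every $C(x)$ lies in the norm-closed span of $\{C(u):u\in V\}$.

Choose a compact set $B$ with $\Sigma B=G$, and let $\delta=\frac12m(B)^{-1/2}$. Since $C(B)$ is norm compact, there are a finite set $F\subseteq V$ and $M>0$ such that
\[ \|C(x)f\|\le M\Big(\sum_{u\in F}\|C(u)f\|^2\Big)^{1/2}+\delta\|f\|,\qquad x\in B,\ f\in\Hi . \]
Inserting this in $\|f\|^2\le\int_B\|C(x)f\|^2\,dm(x)$ gives the claim with $\alpha=(4M^2m(B))^{-1}$.
\end{proof}

In the proof of Theorem~\ref{thm:periodic} we may assume that $V$ is an open ball around $e$ whose radius is at most a third of the minimal distance in $\Lambda$. Then all the clusters that occur are disjoint.

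\subsection{Interpolation}

\begin{proposition}\label{prop:step}
Let $a\in C_r^*(G)$ satisfy $0\le a\le P$. Let $J\subseteq\Lambda$ be non-empty and periodic, and let $\Sigma$ be a periodic set, possibly empty, that is disjoint from $JV$. Suppose that $R^a_\Sigma$ is surjective and that
\begin{equation}\label{eq:room}
\rk a-\dens\Sigma>10^4\dens J .
\end{equation}
Then there is a periodic map $u\colon J\to V$ such that $R^a_{\Sigma\cup T}$ is surjective, where $T=\{\lambda u(\lambda):\lambda\in J\}$.
\end{proposition}

\begin{proof}
The operator $a$ is analytic, since its range lies in $\Hi$. Write $R=R^a_\Sigma$, and let $Q=R^*(RR^*)^{-1}R$ be the projection onto $(\ker R)^\perp$, with $Q=0$ if $\Sigma$ is empty. It is local, it vanishes on $\ker a$, and $\tau(Q)=\dens\Sigma$.

Choose $n$ such that $\Sigma$ and $J$ are $\Gamma_n$-invariant, and let $J_1,\dots,J_N$ be the orbits in $J$. By Lemma~\ref{lem:cluster}, there is a finite set $F\subseteq V$ such that every $J_iF$ is sampling for $\Hi$. Put
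\[ A=R^a_{JF}(1-Q). \]
Since the range of $a$ lies in $\Hi$, we have $\ker A_i=\ker a(1-Q)=\ran Q\oplus\ker a$. Hence $\rk A_i=\rk a-\dens\Sigma$ for each $i$. By \eqref{eq:room} and monotone convergence, there is $L>0$ such that
\[ \tau\big(LA_i^*A_i(1+LA_i^*A_i)^{-1}\big)>10^4\dens J,\qquad 1\le i\le N. \]

Let $w$ be given by Lemma~\ref{lem:balance} for this $L$ and $\theta=10^4$. Suppose that $w_i=L$ for some $i$. Then $S_w\ge LA_i^*A_i$. As $s\mapsto s/(1+s)$ is operator monotone, the average in \eqref{eq:average} would exceed $10^4$, which is impossible. Thus $t_i(w)=10^4$ for all $i$.

Proposition~\ref{prop:selector}(i) gives a periodic selector $T$ such that $\one_TK_w\one_T$ is invertible on $\ell^2(T)$. Since $K_w\le w^{1/2}AA^*w^{1/2}$ and $w$ is an invertible diagonal operator, $\one_TAA^*\one_T$ is invertible on $\ell^2(T)$ as well. So $R^a_T(1-Q)$ is surjective, that is, $R_T^a$ maps $\ker R^a_\Sigma$ onto $\ell^2(T)$. Together with the surjectivity of $R_\Sigma^a$, this proves the proposition.
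\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic} for interpolation]
Let $\dens\Lambda<\kappa$. By regularity there is $a\in C_r^*(G)$ with $0\le a\le P$ and $\rk a\ge\tau(a)>\dens\Lambda$. Choose $n$ so large that $\Lambda$ is $\Gamma_n$-invariant and
\[ \frac{10^4}{\covol(\Gamma_n)}<\rk a-\dens\Lambda . \]
We apply Proposition~\ref{prop:step} to the finitely many $\Gamma_n$-orbits $J$ of $\Lambda$ in turn, letting $\Sigma$ consist of the points already placed. Although the period of $\Sigma$ grows, its density never exceeds $\dens\Lambda$, so \eqref{eq:room} holds at every step. We end with a periodic displacement $\Sigma$ of $\Lambda$ for which $R^a_\Sigma$ is surjective. Since $\ran a\subseteq\Hi$, the set $\Sigma$ is interpolating for $\Hi$.
\end{proof}

\subsection{Sampling}

\begin{proof}[Proof of Theorem~\ref{thm:periodic} for sampling]
Let $\dens\Lambda>\kappa$, and fix $\eta\in(0,\kappa)$ with $20\eta<\dens\Lambda-\kappa$.

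\textbf{Step 1: A nearly critical interpolating subset.} Choose a periodic set $\Lambda_1\subseteq\Lambda$ with $\kappa-\eta<\dens\Lambda_1<\kappa$. Then $J=\Lambda\setminus\Lambda_1$ satisfies $\dens J>20\eta$. By the interpolation part of the theorem, $\Lambda_1$ has a periodic displacement $\Sigma$ within $V$ that is interpolating for $\Hi$. Put
\[ \Hi_0=\{f\in\Hi:f|_\Sigma=0\}. \]
It suffices to find a periodic displacement $T$ of $J$ within $V$ that is sampling for $\Hi_0$. Indeed, write $f\in\Hi$ as $f_0+f_1$ with $f_0\in\Hi_0$ and $f_1\perp\Hi_0$. The open mapping theorem gives $\|f_1\|\lesssim\|f|_\Sigma\|$, and then $\|f_0\|\lesssim\|f_0|_T\|\lesssim\|f|_T\|+\|f_1\|$. So $\Sigma\cup T$ is sampling for $\Hi$.

\textbf{Step 2: A local operator of small rank.} Take an analytic $b_0$ with $P\le b_0\le1$ and $\tau(b_0-P)<\eta/2$, and let $b=(2b_0-1)_+$. Then $b$ lies in $C_r^*(G)$ and its range is contained in that of $b_0$, so it is analytic. Moreover $bP=P$, and Chebyshev's inequality gives $\rk b\le\kappa+2\tau(b_0-P)<\kappa+\eta$.

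The operator $R^b_\Sigma$ is surjective. As before, the projection $Q$ onto $(\ker R^b_\Sigma)^\perp$ is local, vanishes on $\ker b$, and has trace $\dens\Sigma>\kappa-\eta$. It also vanishes on $\Hi_0$. Choose $n$ such that $\Sigma$ and $J$ are $\Gamma_n$-invariant, and let $J_1,\dots,J_N$ be the orbits in $J$. By Lemma~\ref{lem:cluster}, there is a finite set $F\subseteq V$, say with $q$ elements, such that all $J_iF$ are sampling for $\Hi$ with a common lower bound $\alpha>0$. The operator $A=R^b_{JF}(1-Q)$ vanishes on $\ran Q\oplus\ker b$, so
\begin{equation}\label{eq:smallrank}
\rk A\le\rk b-\tau(Q)<2\eta<\tfrac1{10}\dens J .
\end{equation}
For $f\in\Hi_0$ we have $Af=f|_{JF}$, and hence $\|A_if\|^2\ge\alpha\|f\|^2$ for every $i$.

\textbf{Step 3: Selection.} Let $w$ be given by Lemma~\ref{lem:balance} for $\theta=1/10$ and $L=15/\alpha$. By \eqref{eq:average} and \eqref{eq:smallrank}, the average of the $t_i(w)$ is less than $1/10$. So $w_i=L$ for at least one $i$, and therefore
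\begin{equation}\label{eq:lower}
\langle S_wf,f\rangle\ge15\|f\|^2,\qquad f\in\Hi_0 .
\end{equation}
Proposition~\ref{prop:selector}(ii) gives a periodic selector $T$ with $qK_w^{1/2}\one_TK_w^{1/2}+1-K_w\ge1/8$.

We transfer this inequality to $L^2(G)$. The operator $E=w^{1/2}A(1+S_w)^{-1/2}$ satisfies $EE^*=K_w$, so $E=K_w^{1/2}\Theta$ for a partial isometry $\Theta$. Multiplying the inequality by $\Theta^*$ on the left and by $\Theta$ on the right, and adding $1-\Theta^*\Theta$, we obtain
\[ qE^*\one_TE+1-E^*E\ge\tfrac18 . \]
Since $1-E^*E=(1+S_w)^{-1}$, multiplication by $(1+S_w)^{1/2}$ on both sides gives
\[ qA^*w\one_TA+1\ge\tfrac18(1+S_w). \]
For $f\in\Hi_0$, this and \eqref{eq:lower} yield $qL\|f|_T\|^2+\|f\|^2\ge2\|f\|^2$. Thus $T$ is sampling for $\Hi_0$.
\end{proof}

\subsection{Generic deformations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $C(\hL,U)$ is open in the complete metric space $C(\hL,G)$, so it is a Baire space. Let $\Hi\in\mathcal F$, and let $W$ be a clopen window with $\hm(W)\ne\|k_e\|^2$. If $\hm(W)>\|k_e\|^2$, let $\mathcal O(W,\Hi)$ be the set of $\vartheta$ for which $\Lambda(W,\vartheta)$ is sampling for $\Hi$. Otherwise, let it be the set of $\vartheta$ for which $\Lambda(W,\vartheta)$ is interpolating.

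This set is open by Lemma~\ref{lem:restriction}(iii). To see that it is dense, let $\vartheta$ be locally constant. Then $\Lambda(W,\vartheta)$ is periodic with density $\hm(W)$. Apply Theorem~\ref{thm:periodic} to this set with a small neighborhood $V$. Put $\vartheta'(\lambda)=\vartheta(\lambda)u(\lambda\vartheta(\lambda))$ for $\lambda\in\Lambda\cap W$, and $\vartheta'(\lambda)=\vartheta(\lambda)$ for the other $\lambda\in\Lambda$. This defines a locally constant element of $\mathcal O(W,\Hi)$ as close to $\vartheta$ as we wish.

There are countably many sets $\mathcal O(W,\Hi)$. Let $\vartheta$ lie in all of them, let $W$ be any window, and let $\Sigma=\Lambda(W,\vartheta)$. If $\hm(W)>\|k_e\|^2$, then by \eqref{eq:clopen} the set $\Sigma$ contains $\Lambda(W_n^-,\vartheta)$, which is sampling for large $n$. Being separated, $\Sigma$ is then sampling itself. If $\hm(W)<\|k_e\|^2$, then $\Sigma$ is contained in $\Lambda(W_n^+,\vartheta)$, which is interpolating for large $n$. The remaining assertions follow from Proposition~\ref{prop:covolume} and \eqref{eq:ER}.
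\end{proof}

\begin{remark}
If $\mathcal F$ is finite and only finitely many clopen windows are considered, the same proof gives an open dense set of deformations. In that case $\vartheta$ can be chosen locally constant, so that the resulting sets are periodic.
\end{remark}

\begin{remark}
The deformation cannot be omitted. Let $G=G_1\times G_2$ with $G_1=G_2=PSL(2,\R)$, let $\Gamma$ be a product of cocompact lattices, and let $\Hi=\Hi_1\otimes\Hi_2$ be a tensor product of spaces as in Section~\ref{subsec:coherent}. If $\Lambda_1\subseteq G_1$ is periodic with density below the critical density of $\Hi_1$, then $\Lambda_1\times\Lambda_2$ is not sampling for $\Hi$, however dense the periodic set $\Lambda_2$ may be.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Coherent systems from discrete series representations}\label{subsec:coherent}

Let $G$ be semisimple with finite center, and let $(\pi,\Hi_\pi)$ be a discrete series representation with formal dimension $d_\pi$. For a unit vector $\eta\in\Hi_\pi$, put $C_\eta\xi(x)=\langle\xi,\pi(x)\eta\rangle$. By the orthogonality relations, $\Hi=C_\eta\Hi_\pi$ is an invariant reproducing kernel Hilbert space with $\|k_e\|^2=d_\pi$, and its projection $P_\eta=d_\pi C_\eta C_\eta^*$ is norm continuous in $\eta$.

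If $\eta$ is finite under a maximal compact subgroup, then $P_\eta$ is right convolution by a function in Harish-Chandra's Schwartz algebra \cite{HC}, and this algebra is contained in $C_r^*(G)$. By continuity, $P_\eta\in C_r^*(G)$ for every $\eta$. If $\eta$ is an analytic vector, then $\rho(x)C_\eta\xi=C_{\pi(x)\eta}\xi$ is analytic in $x$. In that case $\Hi$ is regular, with $a=b=P_\eta$. A separated set $\Sigma$ is sampling (resp.\ interpolating) for $\Hi$ exactly when $\pi(\Sigma)\eta$ is a frame (resp.\ a Riesz sequence). Theorem~\ref{thm:main} thus gives the following.

\begin{theorem}\label{thm:coherent}
Let $G$ be a connected non-compact linear semisimple Lie group. Let $(\pi_j,\eta_j)$ be countably many pairs consisting of a discrete series representation and a non-zero analytic vector. For every $D>0$ there is a Delone set $\Sigma\subseteq G$ with $\covol_\pm(\Sigma)=1/D$ such that, for all $j$ with $d_{\pi_j}\ne D$,
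\begin{enumerate}
\item $\pi_j(\Sigma)\eta_j$ is a frame if and only if $d_{\pi_j}<D$;
\item $\pi_j(\Sigma)\eta_j$ is a Riesz sequence if and only if $d_{\pi_j}>D$.
\end{enumerate}
If $D=1/\covol(\Gamma)$ for a cocompact lattice $\Gamma$, then $\Sigma$ can be taken to be an arbitrarily small displacement of $\Gamma$.
\end{theorem}

In particular, this applies to the reproducing kernels of those weighted Bergman spaces on a bounded symmetric domain that carry a discrete series representation of a linear group.

\subsection{Paley--Wiener spaces on symmetric spaces}

Write $X=G/K$, where $G$ is the identity component of the isometry group. We normalize $m$ so that $L^2(X)$ is the space of right $K$-invariant functions in $L^2(G)$. A bounded Borel function $\psi$ on the closed positive Weyl chamber defines a Helgason--Fourier multiplier $M_\psi$ on $L^2(X)$, see \cite{He}. We extend it by zero to $L^2(G)$. By the Plancherel theorem, $\tau(M_\psi)=\int\psi\,d\sigma$ for $\psi\ge0$. The projection onto $PW_S(X)$ is the multiplier given by the indicator function of $S$, so $\|k_e\|^2=\sigma(S)$.

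The spherical transforms of the functions in $C_c(K\backslash G/K)$ are uniformly dense in the continuous functions vanishing at infinity, by the Stone--Weierstrass theorem. Hence $M_\psi\in C_r^*(G)$ when $\psi$ is continuous with compact support. In this case the range of $M_\psi$ lies in a bounded spectral subspace of a left-invariant Laplacian on $G$, so it consists of analytic vectors by Nelson's theorem \cite{Ne}. Approximating indicator functions from above and below, we see that $PW_S(X)$ is regular whenever $S$ is bounded, $\sigma(S)>0$ and $\sigma(\partial S)=0$.

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Let $\Gamma\le G$ be a torsion-free cocompact lattice \cite{Bor}. It acts freely on $X$. Choose $g_1,\dots,g_N\in G$ such that the points $g_iK$ lie in distinct $\Gamma$-orbits and $N/\covol(\Gamma)\ge D$. Put $\Lambda=\Gamma\{g_1,\dots,g_N\}$, and choose a window $W$ with $\hm(W)=D$. If $U$ is small, every $\Lambda(W,\vartheta)$ projects bijectively onto a Delone set $Z\subseteq X$.

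Apply Theorem~\ref{thm:main} to the spaces $PW_{S'}(X)$, where $S'$ ranges over the sets of positive measure obtained by intersecting the chamber with a finite union of rational boxes. A compact set $S$ with $\sigma(S)<D$ is contained in such an $S'$ with $\sigma(S')<D$, so $Z$ is sampling for $PW_S(X)$. An open set $S$ with $\sigma(S)>D$ contains such an $S'$ with $\sigma(S')>D$, so $Z$ is interpolating for $PW_S(X)$. For bounded $S$, the space $PW_S(X)$ is contained in a regular space and is therefore localized. So the converse implications follow from \eqref{eq:ER}. For the last assertion, take $N=1$ and $W=\hL$.
\end{proof}

\subsection{Bergman spaces on the ball}

Let $v$ be the normalized volume on $\B^n$. With the norm $\|f\|_\alpha^2=\int|f|^2(1-|z|^2)^\alpha\,dv$, the space $A^2_\alpha$ has reproducing kernel
\[ \frac{c_\alpha}{(1-\langle z,z'\rangle)^{n+1+\alpha}},\qquad c_\alpha=\frac{(\alpha+1)(\alpha+2)\cdots(\alpha+n)}{n!}, \]
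see \cite[Chapter 2]{Zh}. The constant $c_\alpha$ is strictly increasing in $\alpha>-1$. The following elementary lemma reduces Theorem~\ref{thm:ball} to rational $\alpha$.

\begin{lemma}\label{lem:monotone}
Let $Z\subseteq\B^n$ be hyperbolically separated, and let $\alpha>-1$ and $t>0$. If $Z$ is sampling for $A^2_{\alpha+t}$, then it is sampling for $A^2_\alpha$. If $Z$ is interpolating for $A^2_\alpha$, then it is interpolating for $A^2_{\alpha+t}$.
\end{lemma}

\begin{proof}
The binomial series gives monomials $g_j$ with $(1-\langle z,z'\rangle)^{-t}=\sum_jg_j(z)\overline{g_j(z')}$. In particular, $\sum_j|g_j(z)|^2(1-|z|^2)^t=1$. For the first assertion, let $f\in A^2_\alpha$, apply the sampling inequalities of $A^2_{\alpha+t}$ to $fg_j$, and sum over $j$. For the second, note that the Gram matrix of the normalized kernels of $A^2_{\alpha+t}$ is the Schur product of that of $A^2_\alpha$ with a positive semidefinite matrix whose diagonal entries are $1$. Such a Schur product preserves upper and lower bounds.
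\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Let $G=PU(n,1)$, with Haar measure inducing $(1-|z|^2)^{-n-1}dv$ on $\B^n$. Let $\Gamma\le G$ be a torsion-free cocompact arithmetic lattice of simple type. By a theorem of Stover and Toledo \cite[Theorem 1.1]{ST}, which is classical for $n=1$, the preimage of $\Gamma$ in every connected cover of $G$ is residually finite. As in the proof of Theorem~\ref{thm:symmetric}, choose a periodic set $\Lambda$ with $\dens\Lambda\ge c_\beta$ and a ball $U$ such that $g\mapsto g\cdot0$ maps every $\Lambda(W,\vartheta)$ bijectively onto a separated set.

Let $\alpha>-1$ be rational. The projective representation of $G$ on $A^2_\alpha$ lifts to a discrete series representation $\pi$ of a connected cover $G'$ of some finite degree $l$. We give $G'$ the Haar measure and the metric that agree locally with those of $G$. The normalized constant function $\eta$ is an analytic vector, and
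\[ |\langle f,\pi(g)\eta\rangle|^2=c_\alpha^{-1}(1-|z|^2)^{n+1+\alpha}|f(z)|^2,\qquad z=g\cdot0 . \]
Integration over $G'$ gives $d_\pi=c_\alpha/l$.

By residual finiteness, the preimage of $\Gamma$ in $G'$ has a finite-index subgroup that injects into $G$. Hence every periodic set $\Sigma\subseteq G$ is the bijective image of a periodic set in $G'$, whose density is $(\dens\Sigma)/l$. We apply Theorem~\ref{thm:periodic} in $G'$ to the regular space $C_\eta A^2_\alpha$ and project to $G$. It follows that $\Sigma$ has arbitrarily small periodic displacements whose images in $\B^n$ are sampling for $A^2_\alpha$ if $\dens\Sigma>c_\alpha$, and interpolating if $\dens\Sigma<c_\alpha$. Both properties are stable under small displacements, by Lemma~\ref{lem:restriction}(iii) in $G'$.

We can therefore run the Baire argument from the proof of Theorem~\ref{thm:main} for all clopen windows and all rational $\alpha$ at once. Choose $\vartheta$ in the resulting dense $G_\delta$ set and a window $W$ with $\hm(W)=c_\beta$. Then $Z=\Lambda(W,\vartheta)\cdot0$ is sampling for $A^2_\alpha$ for all rational $\alpha\in(-1,\beta)$, and interpolating for all rational $\alpha>\beta$. Lemma~\ref{lem:monotone} extends this to all real $\alpha\ne\beta$.
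\end{proof}

\end{document}
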